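\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fs}{\bar{\mathfrak{s}}}
\newcommand{\fu}{\bar{\mathfrak{u}}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Res}{\operatorname{Res}}
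\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Li}{\operatorname{Li}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\SC}{\mathrm{sc}}
\newcommand{\SSS}{\mathrm{ss}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GSp}{\mathrm{GSp}}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\title{Galois Images of Arbitrary Type and Maximality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Fix a number field $K$ with absolute Galois group $\Gal_K$, a smooth complete variety $X$ over $K$, and an integer $i\ge 0$. For each prime $\ell$ let $V_\ell$ be a $\Gal_K$-stable subspace of $H^i(\bar X,\Q_\ell)$ of dimension $n$. We assume that the resulting representations $\rho_\ell$ are compatible: for $v\nmid\ell$ outside a fixed finite set $\Sigma$ of places, $\rho_\ell$ is unramified at $v$, and the geometric Frobenius $\rho_\ell(\Fr_v)$ has a rational characteristic polynomial $P_v$ independent of $\ell$. Write $\Gamma_\ell$ for the image of $\rho_\ell$ and $\bG_\ell$ for its Zariski closure.

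Let $\bG_\ell^{\SSS}$ be the quotient of $\bG_\ell^\circ$ by its radical, and $\bG_\ell^{\SC}$ its universal cover. Let $\Gamma_\ell^{\SSS}$ be the image of $\Gamma_\ell\cap\bG_\ell^\circ(\Q_\ell)$ in $\bG_\ell^{\SSS}(\Q_\ell)$, and $\Gamma_\ell^{\SC}$ the preimage of $\Gamma_\ell^{\SSS}$ in $\bG_\ell^{\SC}(\Q_\ell)$. We call $\ell$ \emph{exceptional} if $\Gamma_\ell^{\SC}$ is not a hyperspecial maximal compact subgroup, and we write $\cE(x)$ for the number of exceptional primes $\ell\le x$.

Larsen's conjecture, modelled on Serre's theorem on elliptic curves \cite{Se72}, says that $\cE(x)$ is bounded. It is known for abelian varieties \cite{Wi,HL2} and for hyperk\"ahler varieties \cite{HL2,TZ}. For general $X$ there are two main results. Larsen \cite{La1} proved that the exceptional primes have density zero, without a rate. Hui and Larsen \cite{HL1} proved that only finitely many exceptional primes have $\bG_\ell$ of type A, that is, have $\bG_\ell^{\SC}$ geometrically a product of special linear groups. They later reduced the conjecture to an equality between the dimensions of two commutants \cite{HL2}.

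We strengthen both results. The first theorem describes the image for every large $\ell$, whatever the type of $\bG_\ell$. We write $O_\ell(\Gamma)$ for the largest normal pro-$\ell$ subgroup of $\Gamma$.

\begin{thm}\label{main}
For every sufficiently large $\ell$ there are a simply connected semisimple group scheme $\cH_\ell$ over $\Z_\ell$ and an isogeny $\iota$ from its generic fiber onto a subgroup $\bH_\ell\subset\bG_\ell^{\SC}$ such that:
\begin{enumerate}
\item[(i)] $\bH_\ell$ and $\bG_\ell^{\SC}$ have the same rank;
\item[(ii)] $\Gamma_\ell^{\SC}$ contains $\iota(\cH_\ell(\Z_\ell))$, and the index of $O_\ell(\Gamma_\ell^{\SC})\cdot\iota(\cH_\ell(\Z_\ell))$ in $\Gamma_\ell^{\SC}$ is bounded independently of $\ell$;
\item[(iii)] $\ell$ is exceptional if and only if $\bH_\ell\ne\bG_\ell^{\SC}$.
\end{enumerate}
\end{thm}

In type A, (i) forces $\bH_\ell=\bG_\ell^{\SC}$, and we recover \cite[Theorem~1]{HL1}. In the other types we show that $\bH_\ell$ is rarely a proper subgroup.

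\begin{thm}\label{power}
Let $1/2\le\theta<1$, and suppose that no Dedekind zeta function has a zero of real part greater than $\theta$. Then, for every system $\{\rho_\ell\}$ as above,
$$\cE(x)=O\bigl(x^{\theta}(\log x)^2\bigr).$$
\end{thm}

The generalized Riemann hypothesis is the case $\theta=1/2$. A recent preprint of Liu \cite[Theorem~17.1]{Liu}, extending the quasi-Riemann hypothesis of \cite{Op}, establishes the hypothesis for an absolute constant $\theta<1$. With that input, Theorem~\ref{power} gives $\cE(x)=O(x^{1-\epsilon})$ for every system, with an absolute $\epsilon>0$. We keep the hypothesis in the statement because \cite{Liu} is not yet published. It is not used in Theorem~\ref{main} or in the next theorem.

Let $\cA$ be the group of those automorphisms of the character group of a maximal torus of $\bG_\ell$ which preserve the multiset of weights of $V_\ell$. It is finite, it is independent of $\ell$, and it contains the Weyl group $W_\ell$ of $\bG_\ell^\circ$.

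\begin{thm}\label{uncond}
Suppose that for one prime $\ell_1$ the group $\bG_{\ell_1}$ has a split maximal torus and $[\cA:W_{\ell_1}]\le2$. Then there is $c>0$ such that
$$\cE(x)=O\bigl(x\exp(-c(\log\log x)^2)\bigr).$$
\end{thm}

This saves every power of $\log x$. It covers full symplectic or orthogonal monodromy and most other simple groups (Corollary~\ref{simple}). We know of no earlier quantitative bound for $\cE(x)$ outside the cases where the conjecture is proved. We do not prove that $\cE(x)$ is bounded. Lee \cite[\S1]{Lee} reports an announcement by OpenAI that, for pure integral semisimple systems, the geometric isomorphism class of $\bG_\ell^\circ$ is independent of $\ell$. That statement concerns the Zariski closures rather than the compact images, and we do not use it.

The proof of Theorem~\ref{main} starts, as \cite{HL1} does, from Hui's theorem \cite{Hui} that reduction (mod $\ell$) preserves the semisimple rank. We use it to find an element of $\Gamma_\ell$ which separates the roots (mod $\ell$). This element splits the logarithm of each pro-$\ell$ subgroup it normalizes into root spaces, and so lets us lift the root subgroups of Nori's group to $\Z_\ell$. For earlier $\ell$-adic versions of Nori's theory, see \cite{Wi,La2}.

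For the other two theorems, we show that an exceptional prime avoids a certain Frobenius class in the splitting field of $P_v$ for many $v$. We then construct many independent such fields of small discriminant, and take moments. The use of Frobenius tori and their splitting fields comes from Serre and from Larsen and Pink \cite{LP,La1}. The dual problem of counting the places $v$ with a given splitting field is treated by sieve methods in \cite{BHL}.

\section{The Main Theorem}

The words ``large'' and ``bounded'', and all implied constants, refer to bounds depending only on the system (and on $\theta$, where it appears). The \emph{relation lattice} of a torus in $\GL_n$, with an ordering of its $n$ weights, is the kernel of the resulting surjection from $\Z^n$ to its character group. The \emph{size} of a vector in $\Z^n$ is its sup norm.

Semisimplifying $\rho_\ell$ changes neither $\bG_\ell^{\SC}$ nor $\Gamma_\ell^{\SC}$. A finite extension of $K$ replaces $\Gamma_\ell^{\SC}$ by a subgroup of bounded index, which for large $\ell$ contains every pro-$\ell$ subgroup. So it does not change $O_\ell(\Gamma_\ell^{\SC})$, the intersection of the Sylow pro-$\ell$ subgroups. Nor does it change whether a large $\ell$ is exceptional, because a hyperspecial subgroup of $\bG_\ell^{\SC}(\Q_\ell)$ is generated by its pro-$\ell$ subgroups \cite[Theorem~12.4]{Steinberg}. We may therefore assume the following, in this section and the next.
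\begin{enumerate}
\item[(a)] Each $\bG_\ell$ is connected and reductive, and up to permutation the relation lattice $\Lambda$ of a maximal torus of $\bG_\ell$ is independent of $\ell$ (Serre; see \cite[6.12, 6.14]{LP}).
\item[(b)] The map $\Gal_K\to\prod_\ell\Gamma_\ell$ is surjective \cite[Th\'eor\`eme~1 and \S3.2]{SeInd}.
\end{enumerate}

For the rest of this section $\ell$ is large and is dropped from the notation. Let $m$ be the rank of $\bG^{\der}$; we may assume $m>0$. Choose a basis in which $\Gamma\subset\GL_n(\Z_\ell)$, and let $\cR$ be the $\Z_\ell$-span of $\Gamma$ in $M_n(\Z_\ell)$. The action on the composition factors of $\F_\ell^n$ is a ring homomorphism
$$\phi\colon\cR\to M_n(\F_\ell)$$
which reduces characteristic polynomials (mod $\ell$). Its kernel $\Gamma_0$ on $\Gamma$ is pro-$\ell$. A superscript $+$ on a finite group denotes the subgroup generated by the elements of order $\ell$.
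\begin{enumerate}
\item[(c)] There is a semisimple group $\bar\bS\subset\GL_{n,\F_\ell}$, normalized by $\phi(\Gamma)$, such that $\phi(\Gamma)^+=\bar\bS(\F_\ell)^+$. This subgroup has bounded index in $\bar\bS(\F_\ell)$. The relation lattice of a maximal torus of $\bar\bS$ lies in a finite set independent of $\ell$, and $\bar\bS$ has rank $m$.
\end{enumerate}
Here $\bar\bS$ is Nori's group \cite[Theorem~B, 3.6]{Nori}. When $V_\ell$ is the whole cohomology group, (c) follows from \cite[Theorem~A]{Hui}. Everything except the rank passes at once to direct summands. The rank equality for subsystems is obtained in the proof of \cite[Theorem~1]{HL1}, where the rank of $\bar\bS$ appears as the total $\ell$-rank of $\Gamma$.

\begin{lem}\label{log}
Let $Q$ be a closed pro-$\ell$ subgroup of $\Gamma$. Then $\log Q$ is a $\Z_\ell$-submodule of $\cR$. For $g\in Q$ we have $\exp\log g=g$ and $\phi(\log g)=\log\phi(g)$.
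\end{lem}

\begin{proof}
By Cayley--Hamilton, $(g-1)^n\in\ell\Z_\ell[g]$. As $\ell$ is large compared to $n$, the series for $\log g$ converges in $\Z_\ell[g]$, its terms of degree $\ge n$ lie in $\ell\Z_\ell[g]$, and $\exp\log g=g$. This proves the last two claims and shows that $Q$ is torsion-free.

A torsion-free $\ell$-adic analytic pro-$\ell$ group of dimension less than $\ell$ is saturable \cite[Theorem~A]{GK}. So for $g,h\in Q$, the element $g^{\ell^k}h^{\ell^k}$ is the $\ell^k$th power of some $g_k\in Q$. Now $\log g_k\to\log g+\log h$, and $\log Q$ is compact. Thus $\log Q$ is a closed additive subgroup.
\end{proof}

Fix opposite Borel subgroups of $\bar\bS$ over $\F_\ell$, with common maximal torus $\bar\bT$ and unipotent radicals $\bar\bU^\pm$. Let $\fs$ and $\fu^\pm$ be the Lie algebras of $\bar\bS$ and $\bar\bU^\pm$. The weights of $\bar\bS$ are bounded by (c), so its root subgroups are given by truncated exponentials, and $\log\bar\bU^\pm(\F_\ell)=\fu^\pm$. As $\ell$ is large, $\fu^+$ and $\fu^-$ generate $\fs$, and $\bar\bS(\F_\ell)^+$ is perfect. In particular $\bar\bS(\F_\ell)^+$ lies in the image of $\Gamma':=\Gamma\cap\bG^{\der}(\Q_\ell)$. Put
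\begin{align*}
Q^\pm&:=\{g\in\Gamma':\phi(g)\in\bar\bU^\pm(\F_\ell)\},\\
\fL&:=\{Y\in\cR\cap\Lie\bG^{\der}:\phi(Y)\in\fs\}.
\end{align*}
Then $\fL$ is a Lie algebra over $\Z_\ell$, stable under conjugation by $\Gamma$. By Lemma~\ref{log} it contains the submodules $\log Q^\pm$, and
\begin{equation}\label{onto}
\phi(\log Q^\pm)=\fu^\pm,\qquad \phi(\fL)=\fs.
\end{equation}

Let $\cO$ be the ring of integers of the maximal unramified extension of $\Q_\ell$, and extend $\phi$ linearly to $\cR\otimes\cO$. Call $h\in\Gamma$ \emph{separating} if it lies in a maximal torus $\bT$ of $\bG$, with root system $\Phi$, such that the values $\alpha(h)$, $\alpha\in\Phi\cup\{0\}$, have distinct reductions in $\bar\F_\ell$. Then $\bT$ is the centralizer of $h$, so it is defined over $\Q_\ell$. Inertia fixes the reductions of the $\alpha(h)$, so it fixes each root, and $\alpha(h)\in\cO$. The projections to the eigenspaces of $\operatorname{Ad}h$ are polynomials in $\operatorname{Ad}h$ with coefficients in $\cO$. Hence
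$$\fL\otimes\cO=\fL_0\oplus\bigoplus_{\alpha\in\Phi}\fL_\alpha,$$
where $\fL_0$ has rank at most $m$ and each $\fL_\alpha$ has rank at most $1$. Every $h$-stable submodule decomposes in the same way. We regard coroots as elements of the Lie algebra.

\begin{lem}\label{roots}
Let $h$ be separating, and suppose that $\phi(h)$ acts on $\bar\bS$ through an element $\bar h$ of the adjoint group. Then $\bar h$ is regular semisimple. Let $\bar\bT_h\subset\bar\bS$ be the corresponding maximal torus, and let $\Psi:=\{\alpha\in\Phi:\phi(\fL_\alpha)\neq0\}$.
\begin{enumerate}
\item[(i)] There is a Frobenius-equivariant isomorphism $\Q\Phi\to X^*(\bar\bT_h)_\Q$ which carries $\Psi$ onto the root system of $\bar\bS$ and preserves Cartan integers.
\item[(ii)] The set $\Psi$ is a closed subsystem of $\Phi$. For $\alpha,\beta\in\Psi$ we have $[\fL_\alpha,\fL_{-\alpha}]=\cO\alpha^\vee$, and $[\fL_\alpha,\fL_\beta]=\fL_{\alpha+\beta}$ if $\alpha+\beta\in\Phi$.
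\end{enumerate}
\end{lem}

\begin{proof}
By (\ref{onto}), $\bar h$ is diagonalizable on $\fs\otimes\bar\F_\ell$. Its fixed space has dimension at most $m$, and its other eigenspaces are the lines $\phi(\fL_\alpha)$, $\alpha\in\Psi$. As $\bar\bS$ has rank $m$, the element $\bar h$ is regular semisimple and these lines are the root spaces of $\bar\bT_h$. We obtain a bijection $\alpha\mapsto\bar\alpha$ from $\Psi$ to the roots of $\bar\bS$, characterized by $\bar\alpha(\bar h)\equiv\alpha(h)$. It commutes with Frobenius and with negation.

For $\alpha\in\Psi$ let $Y_\alpha$ generate $\fL_\alpha$, and write $[Y_\alpha,Y_{-\alpha}]=c\alpha^\vee$. The element $[[Y_\alpha,Y_{-\alpha}],Y_\alpha]=2cY_\alpha$ has non-zero image under $\phi$, so $c$ is a unit. It follows that $\phi(\alpha^\vee)=\bar\alpha^\vee$. Applying $\phi$ to $[\alpha^\vee,Y_\beta]$ shows that $\langle\beta,\alpha^\vee\rangle$ and $\langle\bar\beta,\bar\alpha^\vee\rangle$ are congruent (mod $\ell$), hence equal. A linear combination of elements of $\Psi$ vanishes exactly when it pairs to zero with all $\alpha^\vee$, $\alpha\in\Psi$, and likewise for $\bar\bS$. So the bijection extends to an isomorphism of rational spans. These have dimension $m$, which gives (i).

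If $\alpha,\beta\in\Psi$ and $\alpha+\beta\in\Phi$, the representation theory of $\mathfrak{sl}_2$ shows that $[Y_{-\alpha},[Y_\alpha,Y_\beta]]$ is a unit multiple of $Y_\beta$. Therefore $\phi([Y_\alpha,Y_\beta])\ne0$, and (ii) follows.
\end{proof}

\begin{lem}\label{exists}
There is a separating element $t\in\Gamma'$, of finite order prime to $\ell$, with $\phi(t)\in\bar\bT(\F_\ell)$.
\end{lem}

\begin{proof}
The group $\GL_n(\C)$ has finitely many conjugacy classes of connected semisimple subgroups. So there is $B_0\ge2$, depending only on $n$, such that the relation lattice of a maximal torus of $\bG^{\der}$ is generated by vectors of size at most $B_0$.

Let $\bar\Lambda$ be the relation lattice of $\bar\bT$. A vector of size at most $B_0$ outside $\bar\Lambda$ defines a non-trivial character of $\bar\bT$. By (c), the common kernel of its Galois conjugates has boundedly many components, so the character kills $O(\ell^{m-1})$ points of $\bar\bT(\F_\ell)$. The group $\bar\bT(\F_\ell)\cap\bar\bS(\F_\ell)^+$ has order $\gg\ell^m$. It therefore contains an element $\bar t$ killed by none of these characters.

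Lift $\bar t$ to an element $t\in\Gamma'$ of finite order prime to $\ell$. Let $\Lambda'$ be the relation lattice of a maximal torus of $\bG^{\der}$ through $t$, the eigenvalues of $t$ being ordered so as to lift those of $\bar t$. The small generators of $\Lambda'$ kill $\bar t$, so $\Lambda'\subset\bar\Lambda$. Both lattices are saturated of corank $m$, so they are equal. The difference of two distinct elements of $\Phi\cup\{0\}$ is represented by a vector of size at most $2$ outside $\Lambda'$, and such a vector does not kill $\bar t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Apply Lemma~\ref{roots} to the element $t$ of Lemma~\ref{exists}; then $\bar\bT_t=\bar\bT$. The closed, Galois-stable subsystem $\Psi$ defines a semisimple $\Q_\ell$-subgroup of $\bG^{\der}$ of rank $m$. Let $\Psi^\pm$ correspond to the roots of $\bar\bU^\pm$. These sets are Galois-stable too.

Each $\fL_\alpha$ is defined over the integers of $\Q_\ell(\alpha(t))$. So we can choose generators $Y_\alpha$ of $\fL_\alpha$, for the simple roots of $\Psi^+$, which are permuted by Galois. They form a pinning of our subgroup. The simply connected Chevalley scheme with this pinning descends to a semisimple group scheme $\cH$ over $\Z_\ell$. Its generic fiber comes with a homomorphism $\iota_0$ to $\bG^{\der}$ with finite kernel. Let $\iota$ be the lift of $\iota_0$ to $\bG^{\SC}$. Then (i) holds.

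By Lemma~\ref{roots}(ii), the root spaces of $\Lie\cH_{\cO}$ are the $\fL_\alpha$, $\alpha\in\Psi$. Let $\cU^\pm\subset\cH$ be the unipotent subgroups attached to $\Psi^\pm$. Since $t$ normalizes $Q^\pm$, the module $(\log Q^\pm)\otimes\cO$ is the sum of its $t$-eigenspaces. For $\alpha\in\Psi^\pm$, its intersection with $\fL_\alpha$ has non-zero image under $\phi$ by (\ref{onto}), and so equals $\fL_\alpha$. Taking Galois invariants gives $\Lie\cU^\pm\subset\log Q^\pm$. Hence
$$\iota_0(\cU^\pm(\Z_\ell))=\exp(\Lie\cU^\pm)\subset Q^\pm\subset\Gamma.$$
The groups $\cU^\pm(\F_\ell)$ generate $\cH(\F_\ell)$ \cite[\S12]{Steinberg}. For large $\ell$, no proper closed subgroup of $\cH(\Z_\ell)$ surjects onto $\cH(\F_\ell)$ \cite{Vasiu}. So the groups $\cU^\pm(\Z_\ell)$ generate $\cH(\Z_\ell)$ topologically, and
\begin{equation}\label{contains}
\iota_0(\cH(\Z_\ell))\subset\Gamma,\qquad\iota(\cH(\Z_\ell))\subset\Gamma^{\SC}.
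\end{equation}
Moreover $\phi\circ\iota_0$ maps $\cU^\pm(\Z_\ell)$ onto $\bar\bU^\pm(\F_\ell)$. Thus $\Gamma^+:=\Gamma_0\cdot\iota_0(\cH(\Z_\ell))$ is the preimage of $\phi(\Gamma)^+$ in $\Gamma$.

To bound the index, let $\Gamma_1$ be the kernel of the action of $\Gamma$ on $\bar\bS$. The image of $\bar\bS(\F_\ell)^+$ has bounded index in the group of $\F_\ell$-automorphisms of $\bar\bS$, so $\Gamma^+\Gamma_1$ has bounded index in $\Gamma$. If $g\in\Gamma_1$, then $t$ and $gtg^{-1}$ are lifts of $\phi(t)$ of order prime to $\ell$. By Schur--Zassenhaus they are conjugate under $\Gamma_0$. Hence $g\in\Gamma_0z$ for some $z\in\Gamma_1\cap\bT(\Q_\ell)$, where $\bT$ is the centralizer of $t$. The pro-$\ell$ part of $z$ lies in $\Gamma^+$. Its prime-to-$\ell$ part $z'$ satisfies $\alpha(z')\equiv1$, and therefore $\alpha(z')=1$, for all $\alpha\in\Psi$. As $\Psi$ has rank $m$, these equations confine the image of $z'$ in $\bG^{\SSS}$ to a group of bounded order. So the image of $\Gamma^+$ has bounded index in $\Gamma^{\SSS}$.

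The map $\bG^{\SC}(\Q_\ell)\to\bG^{\SSS}(\Q_\ell)$ has central kernel of bounded order and abelian cokernel of bounded exponent. The image of $\Gamma_0$ therefore lifts uniquely to a normal pro-$\ell$ subgroup of $\Gamma^{\SC}$. This completes the proof of (ii).

If $\bH=\bG^{\SC}$, then $\iota$ is an isomorphism. The compact group $\Gamma^{\SC}$ then contains a hyperspecial maximal compact subgroup, and so equals it. Conversely, suppose that $\Gamma^{\SC}=\cG(\Z_\ell)$ for a semisimple model $\cG$. The group $\cG(\F_\ell)$ has no proper subgroup of index less than $\ell$ and no non-trivial normal $\ell$-subgroup. By (ii) it is a quotient of $\cH(\F_\ell)$. Comparing orders gives $\dim\bH\ge\dim\bG^{\SC}$, which proves (iii).
\end{proof}

\section{Counting Exceptional Primes}

We use a variant of the $\Gamma$-regular elements of \cite[\S4]{LP}. Fix $B\ge2\cdot n!$ such that $\Lambda$ is generated by $\Lambda\cap\cB$, where $\cB$ is the set of vectors of size at most $B$. Put $b:=|\Lambda\cap\cB|$. For an invertible matrix $g$ with eigenvalues $\lambda=(\lambda_1,\dots,\lambda_n)$, let $\delta(g)$ be the coefficient of $u^b$ in $\prod_{\mu\in\cB}(u+1-\lambda^\mu)$. This is a symmetric Laurent polynomial in $\lambda$ over $\Z$, so it depends only on the characteristic polynomial. For $g\in\bG_\ell(\Q_\ell)$ we can order the eigenvalues so that they satisfy the relations in $\Lambda$, and then
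$$\delta(g)=\prod_{\mu\in\cB\smallsetminus\Lambda}(1-\lambda^\mu).$$

Call $g$ \emph{generic} if $\delta(g)\ne0$. A generic element lies in a unique maximal torus $\bT_g$, and distinct weights take distinct values on it. Galois permutes the weights as it permutes these values. Since the relations in $\cB$ among the eigenvalues generate $\Lambda$, the Galois module $X^*(\bT_g)$ can be read off from the characteristic polynomial.

Call a place $v\notin\Sigma$ \emph{generic} if $\delta(P_v)\ne0$, and let $L_v$ be the splitting field of $P_v$. The permutation action on the roots of $P_v$ preserves their relations in $\cB$. It therefore gives a homomorphism
$$\psi_v\colon\Gal_\Q\to\Gal(L_v/\Q)\hookrightarrow\cA,$$
well defined up to conjugacy. For $v\nmid\ell$, its restriction to $\Gal_{\Q_\ell}$ is the action on the characters of the torus through $\rho_\ell(\Fr_v)$.

Let $q_v$ be the norm of $v$, and let $d_v$ be $q_v$ times the absolute value of the numerator of $\delta(P_v)$. After enlarging $\Sigma$, the roots of $P_v$ are algebraic integers of absolute value $q_v^{i/2}$ \cite[3.3.9]{WeilII}, so $\log d_v\ll\log q_v$. If $\ell\nmid d_v$, then $\delta(P_v)$ is an $\ell$-adic unit. Distinct roots of $P_v$ then have distinct reductions, so $\ell$ is unramified in $L_v$.

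The next lemma is a consequence of Springer's theory \cite[\S6]{Springer}. We recall the argument.

\begin{lem}\label{springer}
Let $\Phi$ be a root system of rank $m$ with Weyl group $W$, and let $\sigma$ be an automorphism of $\Phi$. For $\zeta\in\C^\times$ let $a(\zeta)$ be the largest multiplicity of $\zeta$ as an eigenvalue of an element of $W\sigma$. Then $\sum_\zeta a(\zeta)=m+|\Phi|/2$.
\end{lem}

\begin{proof}
Choose basic invariants $p_k$ of $W$, of degrees $e_k$, with $p_k\circ\sigma=\epsilon_kp_k$. A vector $z$ satisfies $w\sigma z=\zeta z$ for some $w\in W$ if and only if $p_k(z)=0$ whenever $\epsilon_k\ne\zeta^{e_k}$. The map $(p_1,\dots,p_m)$ is finite and surjective, so $a(\zeta)=|\{k:\zeta^{e_k}=\epsilon_k\}|$. Summing over $\zeta$ gives $\sum e_k=m+|\Phi|/2$.
\end{proof}

\begin{prop}\label{forbidden}
Let $\ell$ be a large exceptional prime. There are a maximal torus $\bT'\subset\bG_\ell$ and a lift $f\in\Gal_{\Q_\ell}$ of Frobenius with the following property. The characteristic polynomial $\chi_\ell$ of $f$ on $X^*(\bT')$ differs from that of $f$ on $X^*(\bT_g)$ for every $g\in\Gamma_\ell$ with $\delta(g)\in\Z_\ell^\times$.
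\end{prop}

\begin{proof}
Every such $\bT_g$ is unramified, since distinct weights take values with distinct reductions at $g$. By Lemma~\ref{exists}, $\bG_\ell^{\der}$ splits over an unramified extension.

Suppose first that $\bG_\ell$ is quasi-split. Take $\Psi\subset\Phi$ as in the proof of Theorem~\ref{main}, and let $\sigma$ be the action of Frobenius on $\Phi$. As $\ell$ is exceptional, $\Psi\ne\Phi$. By Lemma~\ref{springer}, applied to $\Phi$ and to $\Psi$, some $w\sigma\in W(\Phi)\sigma$ has a characteristic polynomial which does not occur in $W(\Psi)\sigma$. The group $\bG_\ell^{\der}$ has a reductive model over $\Z_\ell$. By Lang's theorem and the lifting of tori, it has an unramified maximal torus on which Frobenius acts as $w\sigma$. Let $\bT'$ be its centralizer in $\bG_\ell$, and let $f$ be arbitrary.

If $\delta(g)$ is a unit, then $h:=g^{n!}$ is separating because $B\ge2\cdot n!$. Also $\phi(h)$ acts trivially on the Dynkin diagram of $\bar\bS$. By Lemma~\ref{roots}(i), $f$ acts on the span of the roots of $\bT_g$ as Frobenius acts on a maximal torus of $\bar\bS$, that is, as an element of $W(\Psi)\sigma$. For both $\bT'$ and $\bT_g$, the span of the roots has the Galois module $X^*(\bG_\ell)_\Q$ as a complement. So the two characteristic polynomials differ.

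Now suppose that $\bG_\ell$ is not quasi-split, and let $s$ be its $\Q_\ell$-rank. Since $\bT_g$ is unramified, the fixed space of $f$ in $X^*(\bT_g)_\Q$ has dimension at most $s$, for every $f$. The centralizer $\bM$ of a maximal split torus of $\bG_\ell$ is not a torus, and its derived group is anisotropic. By Kneser's theorem \cite[Theorem~6.5]{PR}, $\bM^{\SC}$ is a product of groups $\Res_{F/\Q_\ell}\SL_1(D)$, with $D$ a central division algebra over $F$ of some degree $d\ge2$. The fields $F$ are unramified, because $\bM^{\SC}$ splits wherever $\bG_\ell^{\der}$ does.

In one factor, embed $F':=F(\ell^{1/d})$ in $D$. Let $\bT'\subset\bM$ be a maximal torus whose component in that factor is the norm one torus of $F'/F$. Choose $f$ fixing a $d$th root of $\ell$. It has one orbit on the embeddings of $F$ and at least two on the embeddings of $F'$, so it fixes a non-zero character of the norm one torus. It also fixes the $\Q_\ell$-rational characters of $\bM$, which have rank $s$. Its fixed space in $X^*(\bT')_\Q$ thus has dimension greater than $s$.
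\end{proof}

For any prime $\ell$ and any maximal torus $\bT'\subset\bG_\ell$, let $U(\bT')$ be the set of generic $g\in\Gamma_\ell$ such that $\bT_g$ is $\bG_\ell(\Q_\ell)$-conjugate to $\bT'$. It is open, by the implicit function theorem. By Chevalley's theorem, $\Gamma_\ell$ contains an open subgroup of $\bG_\ell^{\der}(\Q_\ell)$, and hence a Zariski-dense subgroup of the connected center. So $\Gamma_\ell\cap\bT'(\Q_\ell)$ is Zariski-dense in $\bT'$, and $U(\bT')$ is non-empty.

A \emph{local condition} is a non-empty finite set of pairs $(\ell,\bT')$ with distinct primes $\ell$. A place $v\notin\Sigma$ \emph{satisfies} it if $v\nmid\ell$ and $\rho_\ell(\Fr_v)\in U(\bT')$ for each pair. Such a place is generic. By (b) and Chebotarev's theorem, every local condition is satisfied by some place: it suffices to prescribe the class of $\Fr_v$ in a finite quotient of the product of the relevant $\Gamma_\ell$.

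Let $E$ be the intersection of the fields $L_v$ over all generic $v$. The following argument is that of Larsen and Pink \cite[\S8]{LP}.

\begin{lem}\label{disjoint}
Let $M\supset E$ be a finite Galois extension of $\Q$. Any local condition can be enlarged to one which implies $L_v\cap M=E$.
\end{lem}

\begin{proof}
For each field $F$ with $E\subsetneq F\subset M$, choose a generic $v'$ with $F\not\subset L_{v'}$. Choose a new prime $r$, not below $v'$, which splits completely in $L_{v'}$ but not in $F$. Adjoin the pair consisting of $r$ and the split torus through $\rho_r(\Fr_{v'})$. If $v$ satisfies the enlarged condition, then $r$ splits completely in $L_v$, so $F\not\subset L_v$.
\end{proof}

We now set up the sieve. To a large exceptional prime $\ell$ attach its Frobenius class in $\Gal(E/\Q)$ and the polynomial $\chi_\ell$. Each $\chi_\ell$ is the characteristic polynomial of an element of $\cA$, so only finitely many pairs arise. Fix one such pair $(\tau,\chi)$, and let $\cS$ be the set of primes which give it. It suffices to bound the number $\cS(x)$ of primes $\ell\le x$ in $\cS$.

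Fix $\ell_0\in\cS$, with $\bT'$ and $f$ as in Proposition~\ref{forbidden}. Call $v$ \emph{admissible} if it satisfies the local condition $(\ell_0,\bT')$. Let $C$ be the preimage of $\tau$ in $\Gal_\Q$. For admissible $v$, put
$$C_v:=\{\sigma\in C:\psi_v(\sigma)\text{ has characteristic polynomial }\chi\}.$$
This set contains $f$, so its relative Haar measure $\nu_v$ in $C$ is at least $1/|\cA|$. The class function
$$\xi_v:=\nu_v\mathbf 1_C-\mathbf 1_{C_v}$$
factors through $\Gal(L_v/\Q)$ and has absolute value at most $1$. By conjugation invariance it has mean zero on every coset of $\Gal_E$. Write $\xi_v(\ell)$ for its value at the Frobenius of $\ell$ if $\ell\nmid d_v$, and put $\xi_v(\ell):=0$ otherwise. By Proposition~\ref{forbidden}, $\xi_v(\ell)=\nu_v$ for every $\ell\in\cS$ not dividing $d_v$.

Let $v_1,\dots,v_N$ be admissible, of norm at most $y$. Only $O(\log y)$ primes divide more than half of the $d_{v_j}$. So for every $k\ge1$,
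\begin{equation}\label{moment}
\cS(x)\le O(\log y)+\Bigl(\frac{2|\cA|}{N}\Bigr)^{2k}\sum_{\ell\le x}\Bigl(\sum_{j=1}^N\xi_{v_j}(\ell)\Bigr)^{2k}.
\end{equation}

We need the effective Chebotarev theorem. Let $M$ be a Galois extension of $K_0\in\{\Q,K\}$, of absolute degree $n_M$ and absolute discriminant $\Delta_M$. If it is unramified outside a fixed finite set and the divisors of an integer $a\ge1$, then \cite[Proposition~6]{SeCheb}
\begin{equation}\label{disc}
\log\Delta_M\ll n_M\log(2an_M).
\end{equation}
Consider a conjugacy class of density $\kappa$ in $\Gal(M/K_0)$. The number of places of norm at most $x$ with Frobenius in this class is $\kappa\Li(x)$ plus an error. Under the hypothesis of Theorem~\ref{power}, the error is
\begin{equation}\label{cheb1}
O\bigl(x^\theta(\log\Delta_M+n_M\log x)\bigr).
\end{equation}
For $\theta=1/2$ this follows from \cite[Theorem~1.1]{LO}. For general $\theta$ it follows in the same way from the explicit formula \cite[Theorem~7.1]{LO}, using $|x^\rho|\le x^\theta$ and $|\rho|\ge1-\theta$ for the non-trivial zeros $\rho$. Unconditionally, for $\log x\ge10n_M(\log\Delta_M)^2$ the error is
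\begin{equation}\label{cheb2}
O\Bigl(x^\beta+x\exp\bigl(-c_0\sqrt{(\log x)/n_M}\bigr)\Bigr)
\end{equation}
with $c_0>0$ absolute \cite[Theorem~1.3]{LO}. The first term occurs only if $\zeta_M$ has a Siegel zero $\beta$. In that case $\beta$ is a zero of $\zeta_F$ for an intermediate field $F$ with $[F:K_0]\le2$ \cite[Theorem~3]{Stark}, and $1-\beta\gg\Delta_F^{-1}$ \cite[Theorem~1.4]{LO}.

\begin{proof}[Proof of Theorem~\ref{power}]
Let $x$ be large, $N:=\lfloor x\rfloor$, and $\log y:=(\log N)^2$. We claim that there are admissible places $v_1,\dots,v_N$ of norm at most $y$ with $L_{v_j}\cap L_{v_{j'}}=E$ for $j\ne j'$.

Fix a generic place $v_0$. By Lemma~\ref{disjoint}, fix a local condition which implies that $v$ is admissible and that $L_v\cap L_{v_0}=E$. All the $v_j$ will satisfy it. Put $R:=(\log y)^{2/(1-\theta)}$. Let $\Pi_0$ be the set of primes $r\le R$ which split completely in $L_{v_0}$, do not divide $d_{v_0}$, and do not occur in the local condition.

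Suppose that $v_1,\dots,v_{j-1}$ have been chosen. There are $O(N)$ Galois number fields $F\supsetneq E$ contained in one of $L_{v_1},\dots,L_{v_{j-1}}$. None of them lies in $L_{v_0}$. The field $FL_{v_0}$ has bounded degree and its discriminant has logarithm $O(\log y)$. So when we count primes up to $R$, the error (\ref{cheb1}) for this field is $o(R/\log R)$. Hence, for each $F$, at least a third of the primes in $\Pi_0$ fail to split completely in $F$.

Given any family of these fields, some $r\in\Pi_0$ therefore fails to split completely in at least a third of its members. Choosing greedily, we find $O(\log N)$ primes of $\Pi_0$ such that for each $F$ one of them does not split completely in $F$. Their product $a$ satisfies $\log a\ll\log N\log\log N$.

We look for a place $v\nmid a$ which satisfies the local condition and has $P_v\equiv P_{v_0}\pmod a$. By (b), it is enough to prescribe the class of $\Fr_v$ in a Galois extension of $K$ of degree $O(a^{n^2})=y^{o(1)}$. By (\ref{disc}) and (\ref{cheb1}), there is such a place with $q_v\le y$. For $r\mid a$, the congruence shows that the distinct roots of $P_v$ have distinct reductions, all in $\F_r$. So $r$ splits completely in $L_v$. Thus $L_v$ contains none of the fields $F$, and we can take $v_j=v$. This proves the claim.

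For $j\ne j'$, the functions $\xi_{v_j}$ and $\xi_{v_{j'}}$ are independent on each coset of $\Gal_E$, so their product has mean zero. By (\ref{disc}) and (\ref{cheb1}),
$$\sum_{\ell\le x}\xi_{v_j}(\ell)\xi_{v_{j'}}(\ell)\ll x^\theta\log y.$$
Now (\ref{moment}) with $k=1$ gives $\cS(x)\ll\log y+x/N+x^\theta\log y$.
\end{proof}

Without a zero-free strip, we cannot find small primes which fail to split in a given field. We will separate the fields $L_v$ by ramification instead. Let $\cW\subset\cA$ be the union of all conjugates of the groups $\psi_v(\Gal_E)$, for $v$ generic.

\begin{lem}\label{aux}
If $\bG_\ell$ is split, then $\ell$ splits completely in $E$ and $W_\ell\subset\cW$. There is a set $\Pi$ of primes, of positive natural density, such that for $r\in\Pi$ the group $\bG_r$ is split, $r\equiv1\pmod{|\cA|}$, $r$ is not exceptional, and $\cW$ is the union of the conjugates of $W_r$.
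\end{lem}

\begin{proof}
If $\bG_\ell$ is split, each $w\in W_\ell$ is the action of Frobenius on an unramified maximal torus. Take a place which satisfies the corresponding local condition. The case $w=1$ shows that $\ell$ splits completely in $E$, and the general case then gives $w\in\cW$.

Let $\omega$ be a conjugacy class of $\cA$ contained in $\cW$. By Chebotarev's theorem, there are a generic $v'$ and a prime $\ell\nmid d_{v'}$, completely split in $E$, whose Frobenius is mapped into $\omega$ by $\psi_{v'}$. The torus through $\rho_\ell(\Fr_{v'})$ gives a local condition which forces $\psi_v(\Gal_E)$ to meet $\omega$. Using Lemma~\ref{disjoint} repeatedly, choose such a place $v_\omega$ for each $\omega$, so that $E(\mu_{|\cA|})$ and the fields $L_{v_\omega}$ are linearly disjoint over $E$. Some automorphism $\sigma$ of their compositum fixes $E(\mu_{|\cA|})$ and has $\psi_{v_\omega}(\sigma)\in\omega$ for all $\omega$. Let $\Pi$ consist of the large primes whose Frobenius class is that of $\sigma$.

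Let $r\in\Pi$. Taking $\omega=\{1\}$ shows that $\bG_r$ is split, so Galois acts on each of its maximal tori through $W_r$. Hence $W_r$ meets every $\omega$. If $r$ were exceptional, $\chi_r$ would be the characteristic polynomial of an element of $W_r\subset\cW$. One of the elements $\rho_r(\Fr_{v_\omega})$ would then contradict Proposition~\ref{forbidden}.
\end{proof}

Say that a subset of $\Gamma_r$ has \emph{small level} if it is a union of cosets of an open normal subgroup of index $r^{O(1)}$.

\begin{lem}\label{ramify}
Let $r\in\Pi$ be large.
\begin{enumerate}
\item[(i)] The generic $g\in\Gamma_r$ with $\bT_g$ ramified lie in a conjugation-stable set of small level and of measure $O(1/r)$.
\item[(ii)] For each $w\in W_r$ there is a non-empty conjugation-stable set of small level such that, for each generic $g$ in it, the image of inertia on $X^*(\bT_g)$ is generated by a conjugate of $w$.
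\end{enumerate}
\end{lem}

\begin{proof}
We have $\Gamma_r^{\SC}=\cG(\Z_r)$ with $\cG$ split and semisimple. The image $\Omega$ of $\Gamma_r$ in the adjoint group normalizes $\cG(\Z_r)$, so it lies in $\cG^{\ad}(\Z_r)$. It contains the image of $\cG(\Z_r)$, so it has bounded index and contains the kernel of reduction (mod $r$). The connected center of $\bG_r$ is split, so we may work in $\Omega$.

An element with regular semisimple reduction lies in an unramified torus. The proportion of elements of $\cG^{\ad}(\F_r)$ which are not regular semisimple is $O(1/r)$. This gives (i).

For (ii), let $\mathfrak t$ be a split Cartan subalgebra of $\mathfrak g:=\Lie\cG$, with root system $\Phi$. Let $p=(p_1,\dots,p_m)$ be the basic invariant polynomials on $\mathfrak g$. For large $r$, the map $p$ and its Kostant section are defined over $\Z_r$, and the Jacobian $J$ of $p|_{\mathfrak t}$ is a unit times the product of the positive roots.

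Let $d$ be the order of $w$, and let $\pi^d=r$. Since $d\mid r-1$, the extension $\Q_r(\pi)/\Q_r$ is cyclic and totally ramified. Let $s$ generate its Galois group, with $s(\pi)=\zeta\pi$. Choose an element of $\mathfrak t$ on which every root takes a unit value, and write it as $\sum_{k=0}^{d-1}z_k$ with $wz_k=\zeta^kz_k$. Put $z:=\sum\pi^kz_k$. Then $s(z)=wz$, and $|\alpha(z)|>|r|$ for every root $\alpha$. In particular $p(z)\in\Z_r^m$, so $p(z)=p(Y_0)$ for some $Y_0\in\mathfrak g$.

Let $Y\in Y_0+r^{|\Phi|}\mathfrak g$. Then $|p(Y)-p(z)|<|J(z)|^2$. By Hensel's lemma there is a unique $z'\in\mathfrak t\otimes\Z_r[\pi]$ with $p(z')=p(Y)$ and $|z'-z|<|J(z)|$. It is regular, and uniqueness gives $s(z')=wz'$. Now $Y$ is conjugate to $z'$ over $\bar\Q_r$, so inertia acts on the torus centralizing $Y$ through $\langle w\rangle$, surjectively. This torus contains $\exp(rY)$. As $Y$ varies, these exponentials fill a coset in $\Omega$ of the congruence subgroup of level $r^{|\Phi|+1}$. The union of its conjugates is the required set.
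\end{proof}

We also use the following theorem. \emph{If $W$ has index at most $2$ in a finite group $\cA$, and the $\cA$-conjugates of a subgroup $I\subset W$ cover $W$, then $I=W$.} For index $1$ this is due to Jordan. For index $2$ it is due to Saxl \cite{Saxl}, after a reduction by Jehne \cite{Jehne}.

\begin{proof}[Proof of Theorem~\ref{uncond}]
Let $r\in\Pi$. By Lemma~\ref{aux}, the conjugates of $W_r\cap W_{\ell_1}$ cover the normal subgroup $W_{\ell_1}$, so $W_r\supset W_{\ell_1}$. Thus $W_r$ has index at most $2$ in $\cA$, and $\cW=W_r$.

We claim that there is a constant $c_1$ such that, for large $N$ and $\log y:=N^{c_1}$, there are admissible places $v_1,\dots,v_N$ of norm at most $y$ with
\begin{equation}\label{product}
\Gal(L_{v_1}\cdots L_{v_N}/E)=\cW^N.
\end{equation}
Choose distinct primes $r_{j,w}\in\Pi\cap[N^2,2N^2]$, for $1\le j\le N$ and $w\in\cW$. Fix a non-empty, open and closed, conjugation-stable subset $U$ of $U(\bT')\subset\Gamma_{\ell_0}$. Let $\cC_j\subset\Gal_K$ consist of the elements which map into $U$ and, for each $w$, into the set given by Lemma~\ref{ramify}(ii) for $r_{j,w}$ and $w$. For $r=r_{j',w}$ with $j'\ne j$, let $\cC_{j,r}\subset\cC_j$ consist of the elements which also map into the set of Lemma~\ref{ramify}(i) for $r$. By (b), $\cC_j$ has measure at least $N^{-O(1)}$, and $\cC_{j,r}$ has relative measure $O(N^{-2})$ in $\cC_j$.

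Each of these sets involves boundedly many primes. So each is defined in a Galois extension $M/K$ for which $n_M$, $\log\Delta_M$ and $(1-\beta)^{-1}$ are $N^{O(1)}$. For $c_1$ large enough, (\ref{cheb2}) counts the places of norm at most $y$ with Frobenius in each set with error $O(ye^{-N})$. There are only $O(N)$ sets $\cC_{j,r}$ for a given $j$. We can therefore choose $v_j\notin\Sigma$, of norm at most $y$ and prime to $\ell_0$ and to all the $r_{j',w}$, whose Frobenius lies in $\cC_j$ and in no $\cC_{j,r}$.

The left side of (\ref{product}) embeds in the right side. The primes $r_{j,w}$ are unramified in $E$ and in $L_{v_{j'}}$ for $j'\ne j$. So for fixed $j$, the inertia groups above them lie in the $j$th factor. They generate a subgroup which contains an $\cA$-conjugate of every $w\in\cW$. By the theorem of Jordan and Saxl, this subgroup is the whole factor. This proves the claim.

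Now let $x$ be large, and put
$$N:=\lfloor(\log x)^\eta\rfloor,\qquad k:=\lfloor\eta\log\log x\rfloor.$$
By (\ref{disc}), we can fix $\eta>0$ so small that every compositum $M$ of at most $2k$ of the fields $L_{v_j}$ has $n_M$ and $\log\Delta_M$ at most $(\log x)^{1/4}$.

By the Landau--Page theorem \cite[Chapter~14]{Dav}, there is an absolute $c_2>0$ such that at most one quadratic field $F$ with $\log\Delta_F\le(\log x)^{1/4}$ has a real zero of $\zeta_F$ exceeding $1-c_2(\log x)^{-1/4}$. For large $x$, this field is not contained in $E$. If it lies in $L_{v_1}\cdots L_{v_N}$, it defines a character of $\cW^N$ which is non-trivial on some factor. We discard the corresponding place and decrease $N$ by one. Then $F$ lies in none of the fields $M$, and (\ref{cheb2}) gives
$$\sum_{\ell\le x}\prod_{h=1}^{2k}\xi_{v_{j_h}}(\ell)=\Li(x)\int_{\Gal_\Q}\prod_{h=1}^{2k}\xi_{v_{j_h}}+O\bigl(x\exp(-(\log x)^{1/4})\bigr)$$
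for all $j_1,\dots,j_{2k}$. By (\ref{product}), the integral vanishes if some index occurs exactly once. There are at most $N^kk^{2k}$ other tuples. So (\ref{moment}) yields
$$\cS(x)\ll\log y+x\Bigl(\frac{4|\cA|^2k^2}{N}\Bigr)^k+(2|\cA|)^{2k}x\exp\bigl(-(\log x)^{1/4}\bigr).$$
The right side is $O\bigl(x\exp(-\tfrac12\eta^2(\log\log x)^2)\bigr)$.
\end{proof}

\section{Applications and Extensions}

The type A part of the image is maximal even when other factors are present.

\begin{cor}
Write $\bG_\ell^{\SC}=\bG_\ell^A\times\bG_\ell'$, where $\bG_\ell^A$ is the product of the simple factors of type A. For all large $\ell$, the group $\Gamma_\ell^{\SC}$ is the product of a hyperspecial maximal compact subgroup of $\bG_\ell^A(\Q_\ell)$ and a subgroup of $\bG'_\ell(\Q_\ell)$.
\end{cor}

\begin{proof}
Since $\bH_\ell$ contains a maximal torus, it is the product of its intersections with the two factors. The first intersection is $\bG_\ell^A$, by \cite[Lemma~2]{HL1}. So $\Gamma_\ell^{\SC}$ contains a hyperspecial subgroup of $\bG_\ell^A(\Q_\ell)$. By maximality, this subgroup is also the projection of $\Gamma_\ell^{\SC}$ to that factor.
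\end{proof}

For our systems, the next corollary makes quantitative the density one theorem of Patrikis, Snowden and Wiles \cite{PSW}.

\begin{cor}
Suppose that the groups $\bG_\ell$ are connected. The number of primes $\ell\le x$ for which some irreducible constituent of $V_\ell\otimes\bar\Q_\ell$ has reducible reduction is at most $\cE(x)+O(1)$. It therefore satisfies the bounds of Theorems~\ref{power} and~\ref{uncond}, under their respective hypotheses.
\end{cor}

\begin{proof}
Let $\ell$ be large and not exceptional. Each constituent is an irreducible representation of $\bG_\ell^{\SC}$ of dimension at most $n$, so its highest weight is bounded. Its reduction is then an irreducible restricted module for the special fiber of $\cH_\ell$. This module remains irreducible on $\cH_\ell(\F_\ell)$ \cite[\S13]{Steinberg}. Now use (\ref{contains}).
\end{proof}

\begin{cor}\label{simple}
Suppose that for one prime $\ell$ the reductive quotient of $\bG_\ell^\circ$ is split, that its connected center acts by scalars on the semisimplification of $V_\ell$, and that its derived group is one of the following:
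\begin{enumerate}
\item[(i)] a symplectic or special orthogonal group, acting by the sum of the standard representation and a trivial one, possibly zero;
\item[(ii)] a simple group of exceptional type, of type $B_m$ or $C_m$ with $m\ne4$, or of type $D_m$ with $m\ge5$ and $m\ne8$, in any representation.
\end{enumerate}
Then the bound of Theorem~\ref{uncond} holds. In particular, the sum of the reciprocals of the exceptional primes converges.
\end{cor}

\begin{proof}
The group $\cA$ fixes the sum of the weights. Hence it acts faithfully on the rational weight space of the derived group. In case (i) it acts by signed permutations, so $[\cA:W_\ell]\le2$.

In case (ii), the reflections in $\cA$ generate a normal subgroup $W'$. It is an irreducible Weyl group containing $W_\ell$, of the same rank. The quotient $\cA/W'$ embeds in the automorphism group of the Coxeter diagram of $W'$. For the listed types, the classification of reflection subgroups shows that either $W'=W_\ell$, or $W_\ell$ and $W'$ have types $D_m$ and $B_m$. In both cases $[\cA:W_\ell]\le2$.
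\end{proof}

For example, consider smooth projective hypersurfaces over $K$ of a given odd dimension and a given degree at least $3$. Their geometric monodromy on the middle cohomology is open in the symplectic group \cite[5.10]{WeilI}. For a fixed $\ell$, those outside a thin set therefore have $\bG_\ell=\GSp_n$ \cite[\S10.6]{SeMW}, and Corollary~\ref{simple} applies to each of them.

Finally, let $Y$ be a smooth geometrically connected variety over $K$, and let $\mathcal X\to Y$ be smooth and projective. Let $\Gamma_\ell$ now be the image of $\pi_1(Y)$ acting on the $i$th $\ell$-adic cohomology of a geometric fiber. Define $\bG_\ell$ and the exceptional primes as before. This setting includes smooth projective varieties over finitely generated fields of characteristic zero.

\begin{thm}
Fix a closed point $y\in Y$. Every large prime which is exceptional for the family is exceptional for the fiber $\mathcal X_y$. In particular, Theorem~\ref{power} holds for the family.
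\end{thm}

\begin{proof}
The connected geometric monodromy group $\bN$ is a semisimple group over $\Q$ \cite[4.2.9]{HodgeII}, and $\bN_{\Q_\ell}$ is normal in $\bG_\ell^\circ$. So $\bG_\ell^{\SC}=\bN_{\Q_\ell}^{\SC}\times\bG'$, where $\bG':=(\bG_\ell^\circ/\bN_{\Q_\ell})^{\SC}$. By strong approximation \cite[\S5]{Nori}, $\Gamma_\ell^{\SC}$ contains a hyperspecial subgroup of the first factor for large $\ell$. By maximality, $\Gamma_\ell^{\SC}$ is the product of this subgroup and a compact group $\Gamma'\subset\bG'(\Q_\ell)$.

The geometric fundamental group and the decomposition group at $y$ generate a subgroup of finite index in $\pi_1(Y)$. So the connected monodromy group of $\mathcal X_y$ surjects onto $\bG_\ell^\circ/\bN_{\Q_\ell}$, and $\bG'$ is a direct factor of the simply connected group attached to $\mathcal X_y$. Suppose that $\ell$ is not exceptional for $\mathcal X_y$. Projecting to this factor gives a hyperspecial subgroup $\Gamma''\subset\bG'(\Q_\ell)$. On $\Q_\ell$-points, the covering maps have kernels and cokernels of bounded order \cite[\S2.2]{HL2}, so $\Gamma'\cap\Gamma''$ has bounded index in $\Gamma''$. For large $\ell$ it equals $\Gamma''$. Thus $\Gamma'=\Gamma''$, and $\ell$ is not exceptional for the family.
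\end{proof}

\begin{thebibliography}{PSW}

\bibitem[BHL]{BHL}
Burungale, Ashay A.; Hida, Haruzo; Lai, Shilin:
On the Frobenius fields of abelian varieties over number fields, arXiv:2402.07935.

\bibitem[Da]{Dav}
Davenport, Harold:
Multiplicative number theory. Third edition. Graduate Texts in Mathematics 74, Springer-Verlag, New York, 2000.

\bibitem[De1]{HodgeII}
Deligne, Pierre:
Th\'eorie de Hodge. II. \textit{Publ.\ Math.\ IH\'ES} \textbf{40} (1971), 5--57.

\bibitem[De2]{WeilI}
Deligne, Pierre:
La conjecture de Weil. I. \textit{Publ.\ Math.\ IH\'ES} \textbf{43} (1974), 273--307.

\bibitem[De3]{WeilII}
Deligne, Pierre:
La conjecture de Weil. II. \textit{Publ.\ Math.\ IH\'ES} \textbf{52} (1980), 137--252.

\bibitem[GK]{GK}
Gonz\'alez-S\'anchez, Jon; Klopsch, Benjamin:
Analytic pro-$p$ groups of small dimensions. \textit{J.\ Group Theory} \textbf{12} (2009), 711--734.

\bibitem[Hu]{Hui}
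Hui, Chun Yin:
$\ell$-independence for compatible systems of (mod $\ell$) representations. \textit{Compos.\ Math.} \textbf{151} (2015), 1215--1241.

\bibitem[HL1]{HL1}
Hui, Chun Yin; Larsen, Michael:
Type A images of Galois representations and maximality. \textit{Math.\ Z.} \textbf{284} (2016), 989--1003; arXiv:1305.1989.

\bibitem[HL2]{HL2}
Hui, Chun Yin; Larsen, Michael:
Maximality of Galois actions for abelian and hyperk\"ahler varieties. \textit{Duke Math.\ J.} \textbf{169} (2020), 1163--1207.

\bibitem[Je]{Jehne}
Jehne, Wolfram:
Kronecker classes of algebraic number fields. \textit{J.\ Number Theory} \textbf{9} (1977), 279--320.

\bibitem[LO]{LO}
Lagarias, J. C.; Odlyzko, A. M.:
Effective versions of the Chebotarev density theorem. Algebraic number fields (Durham, 1975), 409--464, Academic Press, London, 1977.

\bibitem[La1]{La1}
Larsen, Michael:
Maximality of Galois actions for compatible systems. \textit{Duke Math.\ J.} \textbf{80} (1995), 601--630.

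\bibitem[La2]{La2}
Larsen, Michael:
Exponential generation and largeness for compact $p$-adic Lie groups. \textit{Algebra Number Theory} \textbf{4} (2010), 1029--1038.

\bibitem[LP]{LP}
Larsen, Michael; Pink, Richard:
On $\ell$-independence of algebraic monodromy groups in compatible systems of representations. \textit{Invent.\ Math.} \textbf{107} (1992), 603--636.

\bibitem[Le]{Lee}
Lee, Wonwoong:
On algebraic monodromy groups of odd spin and half-spin representations, arXiv:2612.35208, preprint.

\bibitem[Li]{Liu}
Liu, Baiying:
Zero-free half-planes for Hecke $L$-functions over number fields and Quasi-Riemann Hypothesis, arXiv:2610.26835, preprint.

\bibitem[No]{Nori}
Nori, Madhav V.:
On subgroups of $\GL_n(\F_p)$. \textit{Invent.\ Math.} \textbf{88} (1987), 257--275.

\bibitem[Op]{Op}
OpenAI:
The Quasi-Riemann Hypothesis: a zero-free half-plane $\operatorname{Re}s>7/8$, preprint, September 2026.

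\bibitem[PSW]{PSW}
Patrikis, Stefan; Snowden, Andrew; Wiles, Andrew:
Residual irreducibility of compatible systems. \textit{Int.\ Math.\ Res.\ Not.} (2018), 571--587.

\bibitem[PR]{PR}
Platonov, Vladimir; Rapinchuk, Andrei:
Algebraic groups and number theory. Academic Press, Boston, 1994.

\bibitem[Sa]{Saxl}
Saxl, Jan:
On a question of W. Jehne concerning covering subgroups of groups and Kronecker classes of fields. \textit{J.\ London Math.\ Soc.} (2) \textbf{38} (1988), 243--249.

\bibitem[Se1]{Se72}
Serre, Jean-Pierre:
Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques. \textit{Invent.\ Math.} \textbf{15} (1972), 259--331.

\bibitem[Se2]{SeCheb}
Serre, Jean-Pierre:
Quelques applications du th\'eor\`eme de densit\'e de Chebotarev. \textit{Publ.\ Math.\ IH\'ES} \textbf{54} (1981), 123--201.

\bibitem[Se3]{SeMW}
Serre, Jean-Pierre:
Lectures on the Mordell--Weil theorem. Vieweg, Braunschweig, 1989.

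\bibitem[Se4]{SeInd}
Serre, Jean-Pierre:
Un crit\`ere d'ind\'ependance pour une famille de repr\'esentations $\ell$-adiques. \textit{Comment.\ Math.\ Helv.} \textbf{88} (2013), 541--554.

\bibitem[Sp]{Springer}
Springer, T. A.:
Regular elements of finite reflection groups. \textit{Invent.\ Math.} \textbf{25} (1974), 159--198.

\bibitem[Sta]{Stark}
Stark, H. M.:
Some effective cases of the Brauer--Siegel theorem. \textit{Invent.\ Math.} \textbf{23} (1974), 135--152.

\bibitem[Ste]{Steinberg}
Steinberg, Robert:
Endomorphisms of linear algebraic groups. Memoirs of the American Mathematical Society 80, 1968.

\bibitem[TZ]{TZ}
Tang, Zhichao; Zou, Haitao:
Algebraic monodromy groups and the Mumford--Tate conjecture for hyper-K\"ahler varieties, arXiv:2602.19835, preprint.

\bibitem[Va]{Vasiu}
Vasiu, Adrian:
Surjectivity criteria for $p$-adic representations. I. \textit{Manuscripta Math.} \textbf{112} (2003), 325--355.

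\bibitem[Wi]{Wi}
Wintenberger, Jean-Pierre:
D\'emonstration d'une conjecture de Lang dans des cas particuliers. \textit{J.\ Reine Angew.\ Math.} \textbf{553} (2002), 1--16.

\end{thebibliography}
\end{document}
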